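# The 1/d expansion of the dimer entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Federbush, and its extension by Federbush and Friedland, that the monomer–dimer entropy of $\mathbb Z^d$ has an asymptotic expansion in powers of $1/d$ at every density, including close packing. The remainder at order $N$ is at most $(CN/d)^N$, uniformly in the density, and this is optimal up to the constant $C$. The same theorem gives an expansion to all orders for the logarithm of the number of perfect matchings of the hypercube. We also show that the virial series of the dimer gas converges up to density $1-e^{-cd}$. The proof adapts the fixed-point method of Jansen, Kuna and Tsagkarogiannis for inverting the density–activity relation.

## 1. Introduction

For even $L\ge2$, let $G=(V,E)$ be the Cayley graph of $(\mathbb Z/L\mathbb Z)^d$ with generators $\pm e_1,\dots,\pm e_d$. It is bipartite and regular of degree $D=\kappa d$. Here $\kappa=1$ if $L=2$, in which case $G$ is the hypercube $Q_d$, and $\kappa=2$ otherwise. Let $m_j$ be the number of matchings with $j$ edges, and $\mathrm{pm}(G)$ the number of perfect matchings.

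The *monomer–dimer entropy* $\lambda_d(p)$ of $\mathbb Z^d$ at density $p\in[0,1]$ is the limit of $|V|^{-1}\log m_j$ as $L\to\infty$ and $2j/|V|\to p$. The limit exists by work of Hammersley; see [FF, §2]. The number $\lambda_d(1)$ is the *dimer constant*.

To treat finite graphs as well, put
$$Z_G(z)=\sum_j m_jz^j,\qquad f(z)=\frac{\log Z_G(z)}{|V|},\qquad \lambda_G(p)=\inf_{z>0}\Big(f(z)-\frac p2\log z\Big).$$
Then $\lambda_G$ is concave, $0\le\lambda_G\le\log(D+1)$, and $\lambda_G(1)=|V|^{-1}\log \mathrm{pm}(G)$. The sequence $(m_j)$ is log-concave [HL], so $\lambda_G(2j/|V|)$ differs from $|V|^{-1}\log m_j$ by at most $|V|^{-1}\log(|V|+1)$. It follows that $\lambda_G(p)\to\lambda_d(p)$ as $L\to\infty$.

The mean-field entropy is
$$\lambda^0(p)=\tfrac12\big(p\log D-p\log p-2(1-p)\log(1-p)-p\big).$$

### Previous results

Minc [M] proved in 1980 that $\lambda_d(1)=\frac12(\log 2d-1)+O(d^{-1}\log d)$. The permanent inequalities of Schrijver [S] and Bregman [B] give, for both $\mathbb Z^d$ and $Q_d$,
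$$\frac1{4D}+O(D^{-2})\ \le\ \lambda(1)-\frac{\log D-1}2\ \le\ \frac{\log(2\pi D)}{4D}+O(D^{-2}). \tag{1}$$
To my knowledge, even the order of magnitude of this first correction has remained open. For $Q_d$, the error term $O(d^{-1}\log d)$ is the one quoted in the recent paper [GKW, (1.1)]. Sharper numerical bounds are known in fixed dimension, for instance those of Csikvári [C] and He [He] for $d=3$. For general densities, $\lambda_d(p)=\lambda^0(p)+O(d^{-1}\log d)$ uniformly in $p$; see [FF, §1].

On the basis of a formal cluster expansion, Federbush [F1, F2] conjectured that $\lambda_d(1)$ has a full asymptotic expansion in $1/d$. Federbush and Friedland [FF] extended the conjecture to all $p\in[0,1]$. Butera, Federbush and Pernici [BFP] computed ten terms of the formal expansion. They did so by rearranging the *virial series*
$$\lambda_d(p)-\lambda^0(p)=\sum_{i\ge2}a_i(d)p^i, \tag{2}$$
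whose coefficients are polynomials in $1/d$.

The series (2) is conjectured to converge on $[0,1]$ (see [BFP]), but convergence was known only for small $p$ [F3]. For example, the general virial bound of [JKT] covers $|p|\le D/(2e(2D-1))$, which is about $0.09$ for large $d$.

### New results

Write $\lambda=\lambda_G$ for finite $L$. For $L=\infty$, write $\lambda=\lambda_d$ and $\kappa=2$.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For each $L\in\{2,4,6,\dots\}\cup\{\infty\}$ there are polynomials $b_k(p)$, independent of $d$, such that for all $d,N\ge1$ and all $p\in[0,1]$,*
$$\Big|\lambda(p)-\lambda^0(p)-\sum_{k=1}^{N-1}\frac{b_k(p)}{D^k}\Big|\le\Big(\frac{CN}{D}\Big)^N. \tag{3}$$
*Each $b_k$ is a rational linear combination of $p^{k+1},\dots,p^{2k}$. For $L\ne4$,*
$$b_1=\frac{p^2}4,\qquad b_2=\frac{p^3}{12}+\frac{p^4}8,\qquad b_3=\frac{(1-3\kappa)p^4}{24}+\frac{p^5}2+\frac{p^6}3. \tag{4}$$

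This proves both conjectured asymptotic expansions. In particular,
$$\lambda_d(1)=\frac{\log 2d-1}2+\frac1{8d}+\frac5{96d^2}+\frac5{64d^3}+O(d^{-4}),$$
$$\log\mathrm{pm}(Q_d)=2^{d-1}\Big(\log d-1+\frac1{2d}+\frac5{12d^2}+\frac3{2d^3}+O(d^{-4})\Big).$$
Taking $N=\lfloor D/(eC)\rfloor$ makes the error in (3) exponentially small in $d$, whereas the gap in (1) has order $d^{-1}\log d$.

**Theorem 2.** *There is an absolute constant $c>0$ such that $\max_{[0,1]}|b_k|\ge(ck)^k$ for all $k$ and $L$. Thus (3) is optimal up to the value of $C$. For almost every $p\in[0,1]$, the series $\sum_k b_k(p)D^{-k}$ diverges for every $D$.*

**Theorem 3.** *There is $c>0$ such that, for all large $d$, the virial series (2) has radius of convergence at least $1-e^{-cd}$, and (2) holds for $0\le p<1-e^{-cd}$. Moreover, with $L=\infty$,*
$$a_i(d)=\sum_k(2d)^{-k}\,[p^i]b_k(p).$$

The last identity shows that the expansion in Theorem 1 is the one tabulated in [BFP]. We do not prove convergence of (2) on all of $[0,1]$, nor divergence of the $1/d$ series at the particular point $p=1$.

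### Method

Jansen, Kuna and Tsagkarogiannis [JKT, Lemma 2.1 and Theorem 2.3] write the activity as the density times a correction factor. They characterise this factor by a triangular fixed-point equation, indexed by an arbitrary set of species, in which the activity no longer appears. They then prove convergence by induction against a supersolution.

We use this scheme with the histories of a walk as the species. Once the activity is eliminated, only closed loops remain in the equation. Closed loops are rare in high dimension, so the solution converges beyond close packing, although the activity is infinite there. We keep the loops of length at most $\tau$ and control the longer ones by an $\ell^2$ estimate.

The recursion for matchings on the tree of self-avoiding walks is due to Heilmann and Lieb [HL] and Godsil [Go]. Its spectral use for lattices is developed in [ACH]. Finite-memory walks were used for $1/d$ expansions of the connective constant by Kesten [K], Hara and Slade [HS], and Graham [Gr]. Graham obtained factorial remainder bounds for that problem.

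## 2. A fixed-point equation for the inverse

Fix a finite even $L$ and an integer $\tau\ge8$. For now the dimension is unlimited.

A *letter* is one of the elements $\pm e_i$, $i\ge1$, of $\bigoplus_{i\ge1}\mathbb Z/L\mathbb Z$. A *word* is a finite sequence of letters, viewed as a walk from $0$. A *block* is a nonempty run of consecutive letters. We write $\omega_j$ for the prefix of $\omega$ of length $j$, and $\omega^-$ for $\omega$ with its first letter removed.

- A word is *admissible* if no block of length at most $\tau$ has sum zero.
- A *polygon* is a nonempty zero-sum word of length at most $\tau$ with no proper zero-sum block.
- A *closing* of a nonempty admissible word $\sigma$ is a word $\gamma$ such that $\sigma\gamma$ is a polygon.

Two closings of $\sigma$ are *equivalent* if they differ by a signed permutation of the coordinates not used by $\sigma$. Suppose that $\sigma$ uses $\alpha$ coordinates, and that $\gamma$ has length $n$ and uses $\ell$ new coordinates. With $\varepsilon$ a formal variable, set
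$$W(\sigma,\gamma)=\varepsilon^{n-\ell}\prod_{i=0}^{\ell-1}\big(1-\kappa(\alpha+i)\varepsilon\big).$$

If $\sigma$ lies in the first $d$ coordinates, the class of $\gamma$ has exactly $\prod_{i<\ell}(D-\kappa(\alpha+i))$ members in those coordinates. So at $\varepsilon=1/D$, the weight $W$ is $\varepsilon^n$ times this number.

Every new coordinate occurs at least twice in $\gamma$. Since $\sigma$ has nonzero sum, some coordinate of $\sigma$ also occurs in $\gamma$. Hence
$$n\ge2\ell+1. \tag{5}$$

Our unknowns are formal series $S$ and $T(\omega)$ in $p$ and $\varepsilon$. Here $\omega$ ranges over admissible words, and $T$ is invariant under signed permutations of the coordinates. The equations are
$$\delta(\sigma)=\sum_{[\gamma]}(-pS)^{n}\,W(\sigma,\gamma)\prod_{j=1}^{n-1}T(\sigma\gamma_j)\prod_{j=1}^{n}T(\sigma^-\gamma_j), \tag{6}$$
$$\Phi(\omega)=\sum_{\sigma\text{ nonempty suffix of }\omega}\delta(\sigma),\qquad T(\omega)=\frac1{1+\Phi(\omega)},\qquad S=1+\Phi(e_1). \tag{7}$$
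The sum in (6) is over the finitely many classes of closings of $\sigma$, and $n=|\gamma|$. It is empty if $|\sigma|\ge\tau$, so $T(\omega)$ depends only on the last $\tau-1$ letters of $\omega$. Note that $T(\emptyset)=1$ and $S\,T(e_1)=1$.

For $r>0$ we use the submultiplicative norm
$$\Big\|\sum u_{ij}p^i\varepsilon^j\Big\|=\sum|u_{ij}|\,2^ir^j.$$
Put $K=2\cdot10^6$.

**Proposition 4.** *The system (6)–(7) has a unique solution in $\mathbb Z[\varepsilon][[p]]$. Every monomial $p^i\varepsilon^j$ in $S-1$ or $T(\omega)-1$ satisfies*
$$j\le i\le2j-1. \tag{8}$$
*If $0<r\le1/(K\tau)$, then*
$$\|T(\omega)-1\|\le\tfrac1{100},\qquad\|S-1\|\le\tfrac1{100},\qquad\|S-1+\varepsilon p\|\le r/2. \tag{9}$$

*Proof.* Every term of (6) has an explicit factor $p$. So the coefficients of $p^i$ in $S$ and $T$ are determined by those of lower order. The solution is therefore unique, and iteration from $S=T=1$ reaches each of its coefficients after finitely many steps.

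By (5), the monomials of $p^nW$ satisfy (8). The set of pairs satisfying (8) is closed under addition, so iteration preserves this property.

Put $\theta=2\tau r\le10^{-6}$, and fix $\sigma$ and $n$. Call a letter of $\gamma$ *fresh* if its coordinate has not occurred earlier in $\sigma\gamma$. The last letter is not fresh and is determined by the earlier ones. A class is therefore specified by the positions of its $\ell$ fresh letters and by at most $2\tau$ choices for each of $n-1-\ell$ other letters. Also $\|W\|\le r^{n-\ell}2^\ell$. Using (5), we obtain
$$\sum_{[\gamma]:\,|\gamma|=n}\|W\|\le r\sum_{\ell\le(n-1)/2}\binom{n-1}{\ell}2^\ell\theta^{n-1-\ell}\le r(3\sqrt\theta)^{n-1}.$$

Suppose that the current iterate satisfies $\|S\|\le2$ and $\|T(\omega)\|\le2$ for all $\omega$. The factors in (6) other than $W$ then have product of norm at most $4^n2^{2n-1}$. So the closings of length $n$ contribute at most
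$$8r(48\sqrt\theta)^{n-1}\le8r\cdot20^{-(n-1)}$$
to $\|\delta(\sigma)\|$. Hence $\|\Phi(\omega)\|\le9\tau r<10^{-5}$, and the next iterate satisfies the first two bounds in (9). By induction and Fatou's lemma, so does the solution.

Finally, the closing of $e_1$ of length one contributes $-\varepsilon pS\,T(-e_1)=-\varepsilon p$ to $S$. The longer closings contribute at most $8r/19$ in norm. ∎

From now on, whenever we evaluate these series, we assume
$$D\ge K\tau,\qquad \varepsilon=1/D,$$
and we consider only words in the first $d$ coordinates. By (9) with $r=\varepsilon$, the functions $S$ and $T(\omega)$ are holomorphic in $|p|<2$. They are real for real $p$, and
$$|S'(p)+\varepsilon|\le\varepsilon/2\qquad(|p|\le1). \tag{10}$$

**Lemma 5.** *For every admissible word $\omega$,*
$$\frac1{T(\omega)}=1-p+\varepsilon pS\sum_{s:\ \omega s\text{ admissible}}T(\omega s). \tag{11}$$

*Proof.* Put $w=\varepsilon pS$. At $\varepsilon=1/D$, (6) is a sum over all closings in the first $d$ coordinates, with $(-w)^n$ in place of $(-pS)^nW$. For nonempty $\omega$, splitting off the first letter $s$ of the closing gives
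$$\delta(\omega)=-w\sum_{\omega s\text{ polygon}}T(\omega^-s)-w\sum_{\omega s\text{ admissible}}T(\omega s)T(\omega^-s)\,\delta(\omega s).$$
By (7), $\delta(\sigma)=1/T(\sigma)-1/T(\sigma^-)$ for every nonempty admissible $\sigma$. So the last summand equals $T(\omega^-s)-T(\omega s)$.

The word $\omega^-s$ is admissible exactly when $\omega s$ is either admissible or a polygon, and these two cases are disjoint. Therefore
$$\frac1{T(\omega)}-\frac1{T(\omega^-)}=w\sum_{\omega s\text{ admissible}}T(\omega s)-w\sum_{\omega^-s\text{ admissible}}T(\omega^-s).$$
Thus $1/T(\omega)-w\sum_sT(\omega s)$ is unchanged when the first letter of $\omega$ is removed. At the empty word it equals $1-wD\,T(e_1)=1-p$. ∎

## 3. Comparison with the true density

The density at activity $z$ is the rational function $P(z)=2zf'(z)$. Our approximate inverse of $P$ is
$$\zeta(p)=\frac{\varepsilon pS(p)}{(1-p)^2}.$$
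On the slit disc $U=\{|p|<1\}\setminus(-1,0]$, use principal square roots to define
$$\mu=\sqrt p\,\sqrt{S(p)},\qquad x=\frac{1-p}\mu.$$
Then $\zeta(p)=\varepsilon/x^2$.

**Proposition 6.** *Let $\eta=(16\tau/D)^{\tau/4}$. For $p\in U$ we have $\operatorname{Re}x>0$,*
$$\operatorname{Re}x\ge\tfrac14(1-|p|)\,|\operatorname{Im}p|, \tag{12}$$
*and*
$$|P(\zeta(p))-p|\le\frac{2\eta|x|}{(\operatorname{Re}x)^2}. \tag{13}$$

*Proof.* **Step 1: the real part of $x$.** Write $x=(p^{-1/2}-p^{1/2})S^{-1/2}$. The first factor has real part $(|p|^{-1}-1)\operatorname{Re}\sqrt p$. Its imaginary part has the sign opposite to that of $\operatorname{Im}p$.

By (10), $\operatorname{Re}S'<0$ on the unit disc. Integrating vertically from the real axis shows that $\operatorname{Im}S$ also has the sign opposite to that of $\operatorname{Im}p$. So the imaginary part of $S^{-1/2}$ has the sign of $\operatorname{Im}p$, and its real part is at least $1/2$. Hence
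$$\operatorname{Re}x\ge\tfrac12(1-|p|)\operatorname{Re}\sqrt p>0.$$
Since $\operatorname{Re}\sqrt p\ge|\operatorname{Im}p|/2$, this gives (12).

**Step 2: two recursions.** For a self-avoiding word $\omega$ with vertices $0=v_0,\dots,v_n$ in $G$, define the rational function
$$y(\omega)=\frac{Z_{G-\{v_0,\dots,v_n\}}(z)}{Z_{G-\{v_0,\dots,v_{n-1}\}}(z)}.$$
By vertex transitivity, $y(\emptyset)=1-P(z)$. Splitting matchings according to the partner of $v_n$ gives
$$\frac1{y(\omega)}=1+z\sum_{\omega s\text{ self-avoiding}}y(\omega s). \tag{14}$$

Put $g(\omega)=y(\omega)/x$, evaluated at $z=\zeta(p)$, and put $h(\omega)=\mu T(\omega)$. By (14) and (11),
$$\frac1{g(\omega)}=x+\varepsilon\!\!\sum_{\omega s\text{ self-avoiding}}\!\!g(\omega s),\qquad\frac1{h(\omega)}=x+\varepsilon\!\!\sum_{\omega s\text{ admissible}}\!\!h(\omega s). \tag{15}$$
Moreover,
$$P(\zeta(p))-p=x\big(h(\emptyset)-g(\emptyset)\big). \tag{16}$$

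The self-avoiding words form a finite tree. Induction from its leaves shows that each $g(\omega)$ is finite and has positive real part.

The same holds for $h$. Indeed, there are only finitely many distinct functions $h(\omega)$. The set of $p\in U$ where all of them have nonnegative real part is closed in $U$ and contains $(0,1)$. By (15), the real parts are strictly positive on this set, so it is also open. It therefore equals $U$.

In particular, (15) gives $|g|,|h|\le1/\operatorname{Re}x$.

**Step 3: square-sum bounds.** For $u\in\{g,h\}$, put $\hat u(\omega)=\prod_{j=0}^{|\omega|}u(\omega_j)$ and
$$I_n(u)=\sum_{|\omega|=n}\varepsilon^n|\hat u(\omega)|^2,\qquad J_n(u)=\sum_{|\omega|=n}\varepsilon^n|\hat u(\omega)|^2\operatorname{Re}\frac1{u(\omega)}.$$
The sums run over self-avoiding words for $g$ and over admissible words for $h$. Taking real parts in (15) gives
$$J_n=(\operatorname{Re}x)I_n+J_{n+1},\qquad J_0=\operatorname{Re}u(\emptyset).$$
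Since $J_n\ge0$, it follows that $\sum_{j\ge n}I_j\le J_n/\operatorname{Re}x$. In particular,
$$\sum_nI_n(g)\le(\operatorname{Re}x)^{-2},\qquad\sum_nI_n(h)\le|\mu|/\operatorname{Re}x. \tag{17}$$
Also $|h|\ge|\mu|/2$, so $J_n(h)\le2I_n(h)/|\mu|$. Consequently
$$\sum_n(n+1)I_n(h)=\sum_n\sum_{j\ge n}I_j(h)\le\sum_n\frac{J_n(h)}{\operatorname{Re}x}\le\frac2{(\operatorname{Re}x)^2}. \tag{18}$$

**Step 4: the difference.** Call a word *bad* if it is admissible and its last step is its first self-intersection. For self-avoiding $\omega$, put
$$R(\omega)=\varepsilon\sum_{\omega s\text{ bad}}h(\omega s).$$
Subtracting the recursions (15) gives
$$(g-h)(\omega)=g(\omega)h(\omega)\Big(R(\omega)-\varepsilon\sum_{\omega s\text{ self-avoiding}}(g-h)(\omega s)\Big).$$
Iterating over the finite tree, we get
$$g(\emptyset)-h(\emptyset)=\sum_{\omega\text{ self-avoiding}}(-\varepsilon)^{|\omega|}\hat g(\omega)\hat h(\omega)R(\omega). \tag{19}$$
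There are $D=1/\varepsilon$ letters, so $|R(\omega)|^2\le\varepsilon\sum_{\omega s\text{ bad}}|h(\omega s)|^2$. The Cauchy–Schwarz inequality and (17) now yield
$$|g(\emptyset)-h(\emptyset)|^2\le(\operatorname{Re}x)^{-2}\sum_{\omega\text{ bad}}\varepsilon^{|\omega|}|\hat h(\omega)|^2. \tag{20}$$

**Step 5: long loops.** There are at most $2^\tau(\tau D)^{\tau/2}$ walks of length $\tau$ between two given vertices. To see this, note that each step changes the distance to the target by $\pm1$, and at least half of the steps decrease it. The distance never exceeds $\tau$. A vertex at distance $j$ from the target has at most $j$ neighbours closer to it. So a decreasing step has at most $\tau\le D$ choices, and an increasing step has at most $D$.

A bad word has length $k+\tau$ for some $k\ge1$. By admissibility, it ends at one of the vertices $v_0,\dots,v_{k-1}$. Sum first over its last $\tau$ steps, using $|h|^2\le2$, and then apply (18):
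$$\sum_{\omega\text{ bad}}\varepsilon^{|\omega|}|\hat h(\omega)|^2\le(2\varepsilon)^\tau\,2^\tau(\tau D)^{\tau/2}\sum_kkI_k(h)\le\frac{2\eta^2}{(\operatorname{Re}x)^2}.$$
Together with (16) and (20), this proves (13). ∎

The bound (13) degenerates at close packing, where $x\to0$. There we use the following estimate. The bound on $g$ in its proof is a known consequence of bipartiteness and transitivity; compare [C].

**Lemma 7.** *For $0<p<1$ we have $|P(\zeta(p))-p|\le\min(x,\,2\eta/x)$.*

*Proof.* We first show that $Z_{G-u}Z_{G-v}\le Z_GZ_{G-\{u,v\}}$ for adjacent $u,v$ and $z>0$. Superpose a matching of $G-u$ and a matching of $G-v$. The component of $u$ is an alternating path, possibly trivial. If it contained $v$, it would end at $v$ and have even length, which bipartiteness forbids. Exchanging the two matchings along this path gives a matching of $G$ and a matching of $G-\{u,v\}$. This map is injective and preserves the total number of edges, which proves the inequality.

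By transitivity, it follows that $g(s)\ge g(\emptyset)$ for each letter $s$. Then (15) gives $1/g(\emptyset)\ge g(\emptyset)$, so $0<g(\emptyset)\le1$.

By (10) and $S(0)=1$, we also have $0<h(\emptyset)=\sqrt{pS}\le1$. The first bound now follows from (16). The second is (13). ∎

## 4. The expansion and its remainder

Define
$$\Lambda(p)=\lambda^0(p)-\frac12\int_0^p\log S(q)\,dq.$$
Then $\Lambda'=-\frac12\log\zeta$ on $(0,1)$. By (9) and (10),
$$\frac{\zeta'}{\zeta}=\frac1p+\frac2{1-p}+\frac{S'}S>0.$$
So $\zeta$ increases from $0$ to $\infty$, the variable $x$ decreases from $\infty$ to $0$, and $\Lambda$ is concave.

Put $\mathcal E(q)=f(\zeta(q))-\Lambda(q)-\frac q2\log\zeta(q)$. Then $\mathcal E(0+)=0$ and
$$\mathcal E'(q)=\tfrac12\big(P(\zeta(q))-q\big)\frac{\zeta'(q)}{\zeta(q)}=-\big(P(\zeta(q))-q\big)\frac{x'(q)}{x(q)}.$$
By Lemma 7,
$$|\mathcal E(q)|\le\int_0^\infty\min(1,2\eta x^{-2})\,dx=2\sqrt{2\eta}\le3\sqrt\eta.$$

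Substituting $z=\zeta(q)$ in the definition of $\lambda_G$ gives
$$\lambda_G(p)=\inf_{0<q<1}\big(\Lambda(q)+(p-q)\Lambda'(q)+\mathcal E(q)\big).$$
By concavity, the infimum of the tangent lines is $\Lambda(p)$. This holds at $p=0$ and $p=1$ too, because $\Lambda'$ has only logarithmic singularities there. Hence
$$\sup_{0\le p\le1}|\lambda_G(p)-\Lambda(p)|\le3(16\tau/D)^{\tau/8}. \tag{21}$$

Now regard $\varepsilon$ as a formal variable again, and write
$$-\frac12\int_0^p\log S\,dq=\sum_{k\ge1}b_k^\tau(p)\,\varepsilon^k.$$
By (8), $b_k^\tau$ is a rational linear combination of $p^{k+1},\dots,p^{2k}$. By (9) with $r=1/(K\tau)$,
$$\sum_k|b_k^\tau(p)|\,(K\tau)^{-k}\le1\qquad(0\le p\le1). \tag{22}$$
If $\tau\ge8N$ and $D\ge K\tau$, then (21) and (22) give
$$\Big|\lambda_G-\lambda^0-\sum_{k<N}b_k^\tau D^{-k}\Big|\le3\Big(\frac{16\tau}D\Big)^N+\Big(\frac{K\tau}D\Big)^N\le\Big(\frac{2K\tau}D\Big)^N. \tag{23}$$

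Let $d\to\infty$ in (23), with $L$ and $\tau$ fixed. Asymptotic expansions are unique, so $b_k^\tau$ is the same for all $\tau\ge8(k+1)$. Call this polynomial $b_k$. By (22), $|b_k|\le(16Kk)^k$ on $[0,1]$.

If $D\ge8KN$, then (23) with $\tau=8N$ proves (3).

If $D<8KN$, put $t=16KN/D>2$. Then $\sum_{k<N}|b_k|D^{-k}\le t^N$. Also $|\lambda_G-\lambda^0|\le D+1\le(9K)^N$. So the left side of (3) is at most $(10Kt)^N$. Thus (3) holds in all cases with $C=160K^2$.

Finally, if $L>\tau$, a word of length at most $\tau$ has sum zero modulo $L$ only if it has sum zero over $\mathbb Z$. The system (6)–(7) is then independent of $L$. So $b_k$ is independent of $L$ for $L>8(k+1)$, and letting $L\to\infty$ proves (3) for $\mathbb Z^d$.

## 5. The coefficients

**Proof of (4).** Assume $L\ne4$, and write $\bar e=-e$. By (5), only closings of length one contribute at first order in $\varepsilon$. Thus, modulo $\varepsilon^2$,
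$$S=1-\varepsilon p,\qquad T(e_1)=T(e_1e_2)=1+\varepsilon p,\qquad T(e_1e_2\bar e_1)=1+2\varepsilon p.$$

Closings of $e_1$ have odd length. Those that contribute to $S$ through order $\varepsilon^3$ are the following.

- **Length 1.** The contribution is exactly $-\varepsilon p$.
- **Length 3.** The only class is $e_2\bar e_1\bar e_2$, with $W=\varepsilon^2(1-\kappa\varepsilon)$. Its factors $S$ and $T$ multiply to
$$S^3\,T(e_1e_2)\,T(e_1e_2\bar e_1)\,T(e_2)\,T(e_2\bar e_1)\,T(e_2\bar e_1\bar e_2)=1+4\varepsilon p+O(\varepsilon^2).$$
- **Length 5, with $\ell=2$.** There are four classes. Their polygons have coordinate patterns $123123$, $123132$, $123213$ and $121323$. Each contributes $-\varepsilon^3p^5+O(\varepsilon^4)$.

Therefore
$$S=1-\varepsilon p-\varepsilon^2p^3+\varepsilon^3(\kappa p^3-4p^4-4p^5)+O(\varepsilon^4),$$
$$-\log S=\varepsilon p+\varepsilon^2\big(\tfrac12p^2+p^3\big)+\varepsilon^3\big((\tfrac13-\kappa)p^3+5p^4+4p^5\big)+O(\varepsilon^4).$$
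Integrating in $p$ and dividing by two gives (4). For $\kappa=2$ these polynomials agree with the predictions of [FF]. This completes the proof of Theorem 1. ∎

**Proof of Theorem 2.** Give the monomial $p^i\varepsilon^j$ the grade $2j-i$. By (8), all terms of $S-1$ and $T-1$ have grade at least one. So the grade-one part of $-\log S$ equals that of $-\delta(e_1)$, computed with $S=T=1$ in (6). It follows that the coefficient of $p^{2k-1}\varepsilon^k$ in $-\log S$ is the number of classes of closings of $e_1$ with $n=2k-1$ and $\ell=k-1$.

For each permutation $\pi$ of $\{2,\dots,k\}$, the word
$$e_1e_2\cdots e_k\,\bar e_1\bar e_{\pi(2)}\cdots\bar e_{\pi(k)}$$
is a polygon. Indeed, a zero-sum block must meet both halves, so it contains the letter $\bar e_1$. It then contains the initial letter $e_1$, hence the whole first half, hence the whole word.

These polygons give $(k-1)!$ distinct classes. So $b_k$ has degree $2k$ and leading coefficient at least $(k-1)!/(4k)$. Chebyshev's extremal theorem gives
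$$\max_{[0,1]}|b_k|\ge2\cdot4^{-2k}\,\frac{(k-1)!}{4k}\ge(ck)^k.$$
As $d\to\infty$, the left side of (3) multiplied by $D^N$ tends to $|b_N(p)|$. This proves the optimality statement.

For divergence we use Pólya's inequality. It states that if a polynomial $u$ has degree $n$ and leading coefficient $a$, then $\{t\in\mathbb R:|u(t)|\le M\}$ has measure at most $4(M/(2|a|))^{1/n}$. Hence, for each integer $B$, the measure of $\{p:|b_k(p)|\le B^k\}$ tends to zero as $k\to\infty$. If the series converges at $p$ for some $D$, then there is an integer $B$ with $|b_k(p)|\le B^k$ for all $k$. Such points form a null set. ∎

## 6. Convergence of the virial series

**Proof of Theorem 3.** Fix a finite even $L\ge4$. Take $\tau=\lfloor D/K\rfloor$ and $\beta=\eta^{1/6}$. Then $\beta\le2^{-\tau/6}$ is exponentially small in $d$. We take $d$ large enough that $\tau\ge8$ and $\beta<1/384$. Put
$$\Delta(p)=P(\zeta(p))-p.$$

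*The function $\Delta$ is holomorphic in the unit disc.* It is meromorphic there, and it has no pole in $U$ by Proposition 6. For $-1<p\le0$, we have $z=\zeta(p)\le0$. By (11), the positive numbers $\tilde y(\omega)=(1-p)T(\omega)$ satisfy
$$\frac1{\tilde y(\omega)}=1-|z|\sum_{\omega s\text{ admissible}}\tilde y(\omega s).$$
Comparing with (14) and inducting from the leaves gives $0<y(\omega)\le\tilde y(\omega)$ at this $z$. So $P=1-y(\emptyset)$ has no pole at $z$.

*The function $\Delta$ is small.* Let $\rho=1-\beta$. On the circle $|p|=\rho$ we have $|x|\le3$ and $|p^2-\rho^2|\le2|\operatorname{Im}p|$. So (12) and (13) give
$$\big|(p^2-\rho^2)^2\Delta(p)\big|\le384\,\eta\beta^{-2}$$
on this circle, and hence inside it by the maximum principle. For $|p|\le1-2\beta$ we have $|p^2-\rho^2|\ge\beta$. Therefore
$$|\Delta(p)|\le384\,\eta\beta^{-4}=384\beta^2<\beta\qquad(|p|\le1-2\beta).$$

*Exact inversion.* Let $|q|<1-3\beta$. By Rouché's theorem, the equation $p+\Delta(p)=q$ has a unique solution $p=\psi(q)$ in $|p|<1-2\beta$. This solution is simple, holomorphic in $q$, and real for real $q$.

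Put $z(q)=\zeta(\psi(q))$, so that $P(z(q))=q$. We have $\psi(0)=0$ and $P(z)=Dz+O(z^2)$. Hence
$$S_G(q)=\frac{D\,z(q)(1-q)^2}{q}$$
is holomorphic and has no zeros in $|q|<1-3\beta$, with $S_G(0)=1$. It is therefore positive for real $q$.

For $0<q<1-3\beta$, the positive number $z(q)$ is the minimiser defining $\lambda_G(q)$, because $f(e^t)$ is convex in $t$. Thus $\lambda_G'(q)=-\frac12\log z(q)$, and
$$\lambda_G(q)-\lambda^0(q)=-\frac12\int_0^q\log S_G(t)\,dt. \tag{24}$$

Since $|\psi|<1-2\beta$, the function $z(q)$ is bounded uniformly in $L$. By the Schwarz lemma, so is $S_G$. By the theorems of Montel and Hurwitz, along a subsequence $L\to\infty$ the functions $S_G$ converge locally uniformly to a holomorphic function without zeros. Passing to the limit in (24) shows that $\lambda_d-\lambda^0$ extends holomorphically to $|q|<1-3\beta$. This proves the first assertion.

*Identification of the coefficients.* In the finite sum (19), $R(\omega)=0$ unless $|\omega|\ge\tau$. Since $|g|,|h|\le1/x$ for $0<p<1$, equations (16) and (19) give
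$$\Delta(p)=O(x^{-2\tau-2})=O(p^{\tau+1})\qquad(p\downarrow0).$$
Hence $\psi(q)=q+O(q^{\tau+1})$ and $S_G(q)=S(q)+O(q^\tau)$. So $\lambda_G-\lambda^0$ and $\Lambda-\lambda^0$ have the same Taylor coefficients through order $\tau$.

Only $k<i$ contributes to the coefficient of $p^i$ in $\sum_kb_k^\tau D^{-k}$. For these $k$ we have $b_k^\tau=b_k$ as soon as $\tau\ge8i$. Letting $L\to\infty$ gives the stated formula for $a_i(d)$ whenever $\lfloor2d/K\rfloor\ge8i$ and $d$ is large. Both sides are polynomials in $1/d$ [BFP], so the formula holds for all $d$. ∎
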